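# Golfing with fresh batches: the exact order of restricted isometry for Pauli measurements and random Toeplitz matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, how many measurements two standard structured ensembles need for the restricted isometry property. For random Pauli measurements of $d\times d$ matrices of rank $r$, the answer is $rd\log d\,\log(ed/r)$, and with fewer measurements universal recovery is impossible. The previous bound was $O(rd\log^6d)$. For random Toeplitz matrices acting on $k$-sparse vectors in $\mathbb R^N$, the answer is $k\log N+k\log k\log\log k$. The previous bound was $O(k\log^2k\log^2N)$. Both upper bounds use a golfing scheme whose independent batches are manufactured by optimal transport.

## 1. Results

Logarithms are natural. The letters $C,c$ denote positive absolute constants that may change from line to line.

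### 1.1 Pauli measurements

Let $d=2^n\ge2$ and $1\le r\le d$. Draw $P_1,\dots,P_m$ independently and uniformly from the $d^2$ Hermitian $n$-qubit Pauli matrices. With $\|\cdot\|_q$ the Schatten norm, put
$$\delta_r=\sup\Big\{\Big|\frac dm\sum_{a=1}^m|\operatorname{tr}(P_aX)|^2-1\Big|:\ X\in\mathbb C^{d\times d},\ \operatorname{rank}X\le r,\ \|X\|_2=1\Big\}.$$
If $\delta_{5r}$ is below a small absolute constant, nuclear norm minimization recovers all matrices of rank at most $r$ from the same observables [RFP]. This is the basis of universal compressed-sensing tomography.

**Previous results.** Liu [Liu] proved that $m\ge C\delta^{-2}rd\log^6d$ gives $\delta_r\le\delta$ with high probability. For $r=1$ this is Aubrun's bound for randomizing channels [Aub]. Liu's bound is still the one quoted in 2026 [QWZ, CHY], and I know of no better one. Gross [Gro] showed that $O(rd\log^2d)$ observables recover one fixed matrix, and obtained lower bounds from stabilizer states.

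**Theorem 1.** Let $m_*=rd\log d\,\log(ed/r)$.

(a) If $0<\delta<1$, $t>0$ and $m\ge C\delta^{-2}(m_*+rdt)$, then $\delta_r\le\delta$ with probability at least $1-e^{-t}$.

(b) If $d\ge C$, then $\delta_r\ge c\min\{1,\sqrt{m_*/m}\}$ with probability at least $0.9$.

(c) If $m\le cm_*$, then with probability at least $0.9$ there are two density matrices of rank at most $r$, with orthogonal ranges, that have the same expectation on every $P_a$.

The bound is therefore sharp in $r$, $d$ and $\delta$ together. The threshold for universal recovery is $\Theta(m_*)$, whatever algorithm is used.

### 1.2 Toeplitz matrices

Let the $\xi_s$ be independent standard Gaussians or independent uniform signs. For $m\le N$ let
$$\Phi=m^{-1/2}(\xi_{i-j})_{0\le i<m,\ 0\le j<N}.$$
The indices lie either in $\mathbb Z$, giving a Toeplitz matrix, or in $\mathbb Z_N$, giving consecutive rows of a circulant. Let $\delta_k(\Phi)$ be the supremum of $\big|\|\Phi x\|_2^2-1\big|$ over $k$-sparse unit vectors.

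**Previous results.** For fixed distortion, the sufficient number of rows fell from $k^2\log N$ [HBRN] to about $(k\log N)^{3/2}$ [RRT]. Krahmer, Mendelson and Rauhut [KMR] then reached $k\log^2k\log^2N$. The later improvements I know of [MRW, HPX] require randomly selected rows. Every matrix needs $ck\log(eN/k)$ rows.

**Theorem 2.** Let $2\le k\le N$ and $\Lambda=k\big(\log N+\log k\,\log\log(8k)\big)$. For all $\delta,\gamma\in(0,\frac12]$ there are $C_{\delta,\gamma},c_\gamma>0$ such that:

(a) If $m\ge C_{\delta,\gamma}\Lambda$, then $\mathbb P(\delta_k(\Phi)\le\delta)\ge1-\gamma$.

(b) If $m\le c_\gamma\Lambda$, then $\mathbb P(\delta_k(\Phi)\le\frac12)\le\gamma$.

For $k\le N^{1/\log\log N}$, Toeplitz matrices thus need the same order of rows as fully independent Gaussian matrices. For $k=N^\alpha$ with $0<\alpha<1$, they need $\Theta(k\log N\log\log N)$ rows, so the natural guess $O(k\log N)$ is false. Theorem 2 does not cover arbitrary row sets, and I do not claim that its dependence on $\delta$ is sharp.

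### 1.3 Method and credit

Our method has parallels in the paper of Zhang, Lin and Zhang [ZLZ] on robust matrix completion in a general basis. Following Gross, they use a *golfing scheme*: a dual variable is assembled from basis elements, the residual shrinks geometrically, and each round uses an independent batch of samples. Their algorithm also recovers the whole structure from a small *seed*.

For restricted isometry, the worst signal depends on all the randomness, so independent batches are not available. We golf towards that signal and record the steps as a seed (Lemma 3). We then create independent batches by transport, at a cost bounded by the entropy of the seed (Lemma 4).

Lemma 3 is a form of the mistake bound for mirror descent [GLS]. Burstein, Iosevich and Krause [BIK] recently used entropic mirror descent to show that $O(k\log(2k)\log(eN/k))$ random Fourier rows suffice. Theorem 1(a) is a noncommutative counterpart of their result. The decomposition into levels follows Bourgain [Bou] and Haviv and Regev [HR]. Section 4 combines Gross's stabilizer states with the subspace-counting idea of Błasiok et al. [BLLMR].

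## 2. Tools

We write $|\cdot|$ for Euclidean norms. Complex spaces are treated as real spaces, with the real part of the Hermitian inner product. A standard Gaussian vector has independent $N(0,1)$ real coordinates. $H$ denotes Shannon entropy.

### 2.1 Published facts

Call a norm *$\kappa$-smooth* if
$$\|Y+Z\|^2+\|Y-Z\|^2\le2\|Y\|^2+2\kappa\|Z\|^2\quad\text{for all }Y,Z.$$
This property passes to $\ell_2$-sums. By induction it gives $\mathbb E\|\sum_ag_aZ_a\|^2\le\kappa\sum_a\|Z_a\|^2$ for independent $N(0,1)$ variables $g_a$.

**(F1)** [BCL] For $q\ge2$, the Schatten $q$-norm is $(q-1)$-smooth. Hence so is the complex $\ell_q$ norm.

**(F2)** [T1] Suppose $\mu$ has finite relative entropy $\mathrm{KL}(\mu)$ with respect to standard Gaussian measure. Let $T_\mu$ be the Knothe–Rosenblatt map, built from successive conditional quantile transforms. It sends $\mu$ to standard Gaussian measure, and $\int|z-T_\mu z|^2d\mu\le2\,\mathrm{KL}(\mu)$.

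**(F3)** (Sudakov–Fernique [BLM].) If the increments of one centered Gaussian process are dominated in $L^2$ by those of another, then so is its expected supremum.

**(F4)** (Talagrand–Bousquet [BLM].) Let $\Delta$ be the supremum of the absolute deviations of $m$-sample empirical means, over a class of functions with $0\le f\le U$ and $\mathbb Ef^2\le U$. With probability at least $1-e^{-t}$, we have $\Delta\le2\mathbb E\Delta+C\sqrt{Ut/m}+CUt/m$.

**(F5)** (Sudakov minoration [T2] and convex concentration [BLM].) Let $t_1,\dots,t_L$ be orthonormal vectors with entries bounded by $b$ in modulus, and let $\xi$ be a Gaussian or sign vector. Then $F=\max_l\langle t_l,\xi\rangle$ satisfies $\mathbb EF\ge c\min\{\sqrt{\log L},1/b\}$ and $\mathbb P(F\le\mathbb EF-t)\le Ce^{-ct^2}$.

**(F6)** [FR, Ch. 10] If $k\ge2$ and an $m\times N$ matrix has $\delta_k\le\frac12$, then $m\ge k$ and $m\ge ck\log(eN/k)$.

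### 2.2 Golfing produces a short seed

**Lemma 3.** Let $\|\cdot\|$ be a $\kappa$-smooth norm on a Euclidean space $E$, with dual norm $\|\cdot\|_*$. Let $A_1,\dots,A_M:E\to\mathbb R^\ell$ be linear maps with $\|A_a^*v\|\le\lambda|v|$. Fix tolerances $\eta_1,\eta_2,\dots>0$.

To each $x$ with $\|x\|_*\le\sigma$ one can assign words $w_1,w_2,\dots$, over a fixed alphabet of at most $M5^\ell$ letters, such that $(w_1,\dots,w_j)$ alone determines a point $y_j\in E$, and
$$\max_a|A_a(x-y_j)|\le\eta_j,\qquad\sum_j\eta_j^2\operatorname{len}(w_j)\le8\kappa\lambda^2\sigma^2 .$$

*Proof.* Put $\Psi(Y)=\|Y\|^2/(4\kappa\lambda^2)$, and fix a subgradient $\nabla\Psi(Y)$ at each $Y$. Smoothness and the inequality $\Psi(Y-Z)\ge\Psi(Y)-\langle\nabla\Psi(Y),Z\rangle$ give
$$\Psi(Y+Z)\le\Psi(Y)+\langle\nabla\Psi(Y),Z\rangle+\frac{\|Z\|^2}{2\lambda^2}.$$
Fix a $\frac12$-net of the unit sphere of $\mathbb R^\ell$ with at most $5^\ell$ points, and start from $Y=0$.

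In round $j$, repeat the following step while some $a$ has $|A_a(x-\nabla\Psi(Y))|>\eta_j$. Choose a net point $v$ with $\langle v,A_a(x-\nabla\Psi(Y))\rangle\ge\eta_j/2$, append $(a,v)$ to $w_j$, and add $\frac{\eta_j}2A_a^*v$ to $Y$. When the round ends, set $y_j=\nabla\Psi(Y)$.

Each step in round $j$ increases $\langle x,Y\rangle-\Psi(Y)$ by at least $\eta_j^2/4-\eta_j^2/8=\eta_j^2/8$. This quantity starts at $0$ and is at most $\sigma\|Y\|-\Psi(Y)\le\kappa\lambda^2\sigma^2$. So every round ends, and the length bound holds. ∎

Gibbs' inequality says that $H(w)\le\mathbb E\log(1/\pi(w))$ for every probability mass function $\pi$. For a random word over $Q$ letters, take $\pi(w)=\frac12(2Q)^{-\operatorname{len}(w)}$ to get
$$H(w)\le\mathbb E\operatorname{len}(w)\,\log(2Q)+\log2.\tag{1}$$

A *transcript* is a sequence of discrete random variables $\tau_1,\tau_2,\dots$ of finite entropy, each of which determines the previous one. We take $\tau_0$ constant. If $\eta_j=2^{-j}\eta_0$, the chain rule gives
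$$\sum_j\eta_j^2H(\tau_j)\le\tfrac43\sum_j\eta_j^2H(\tau_j\mid\tau_{j-1}).\tag{2}$$

### 2.3 Fresh batches

**Lemma 4.** Let $g=(g_a)_{a\in A}$ be a finite family of independent standard Gaussian vectors. Let $\tau_1,\dots,\tau_J$ be a transcript that is a function of $g$. Let $S_1,\dots,S_J$ partition $A$, with $S_j$ determined by $\tau_j$. Define the filtration
$$\mathcal F_j=\sigma(\tau_j,\ g_{S_1\cup\dots\cup S_{j-1}}),\qquad\mathcal F_{J+1}=\sigma(g).$$
Then there is a family $\tilde g$ such that, for every $j$:

1. $\tilde g_{S_j}$ is $\mathcal F_{j+1}$-measurable;
2. conditionally on $\mathcal F_j$, $\tilde g_{S_j}$ is standard Gaussian;
3. $\mathbb E|g_{S_j}-\tilde g_{S_j}|^2\le2H(\tau_j)$.

*Proof.* Condition on a value of $\tau_j$ that has probability $p>0$. This fixes $S_j$ and $U=S_1\cup\dots\cup S_{j-1}$. The conditional law of $g$ has relative entropy $\log(1/p)$.

Let $\mu$ be the law of $g_{S_j}$ given this value and given $g_U$. By the chain rule for relative entropy, the average of $\mathrm{KL}(\mu)$ over $g_U$ is at most $\log(1/p)$. Set $\tilde g_{S_j}=T_\mu(g_{S_j})$. The map $T_\mu$ is built from conditional distribution functions, so this is a measurable function of $(\tau_j,g_U,g_{S_j})$. Apply (F2) and average over $\tau_j$. ∎

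### 2.4 Levels

Let $\eta_j=2^{-j}\eta_0$, and let $u_a$ ($a\in A$) be random vectors with $|u_a|\le\eta_0$. Suppose $\tau_j$ determines vectors $v_{a,j}$ with $|u_a-v_{a,j}|\le\eta_j$.

Given $J\ge1$, let $j(a)$ be the first $j\in[1,J)$ with $|v_{a,j}|>2\eta_j$, or $J$ if there is none. The *levels* $S_j=\{a:j(a)=j\}$ partition $A$, and $\tau_j$ determines $S_j$. Moreover,
$$|u_a|\le6\eta_{j(a)},\qquad\sum_j\eta_j^2\,\#S_j\le\sum_a|u_a|^2+\eta_J^2\,\#A.\tag{3}$$
The first bound is immediate if $j(a)=1$, and otherwise follows from $|v_{a,j(a)-1}|\le2\eta_{j(a)-1}$. The second holds because $|u_a|>\eta_{j(a)}$ whenever $j(a)<J$.

## 3. Proof of Theorem 1(a)

Let $K=\{X=X^*:\|X\|_1\le\sqrt r,\ \|X\|_2\le1\}$ and $u_a(X)=\operatorname{tr}(P_aX)$. Then $\mathbb E\,u_a(X)^2=\|X\|_2^2/d$, and $|u_a|\le\sqrt r$ on $K$. Put
$$\Delta=\sup_{X\in K}\Big|\frac dm\sum_au_a(X)^2-\|X\|_2^2\Big|.$$
A matrix of rank at most $r$ and Frobenius norm one has the form $X_1+iX_2$ with $X_1,X_2\in K$. Hence $\delta_r\le2\Delta$.

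Fix $P_1,\dots,P_m$, and set
$$D=r\log(ed/r),\qquad R^2=\frac md+\sup_K\sum_au_a(X)^2 .$$
We claim that, for independent $N(0,1)$ variables $g_a$,
$$\mathbb E_g\sup_K\sum_ag_au_a(X)^2\le CR\sqrt{D\log d}.\tag{4}$$
It suffices to treat a finite subset of $K$. Let $X=X(g)$ be a maximizer over that subset.

**The seed.** Use the Schatten norm with $q=2+\log(d/r)$. Every Pauli matrix has norm $\lambda=d^{1/q}$. By Hölder's inequality, the dual norm is at most $\sigma=r^{1/2-1/q}$ on $K$. So $\kappa\lambda^2\sigma^2\le e^2D$, where $\kappa=q-1$.

Apply Lemma 3 to all $d^2$ Pauli functionals, with $\eta_j=2^{-j}\sqrt r$. Let $\tau_j=(w_1,\dots,w_j)$. By (1) and (2),
$$\sum_j\eta_j^2H(\tau_j)\le CD\log d .$$
Let $J\ge1$ be least with $\eta_J\le d^{-1/2}$, so that $J\le C\log d$. Form the levels from $v_{a,j}=u_a(y_j)$. By (3), $\sum_j\eta_j^2\#S_j\le R^2$. Take $\tilde g$ from Lemma 4.

**The cost of replacing $g$ by $\tilde g$.** By (3) and Cauchy–Schwarz,
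$$\mathbb E\sum_a(g_a-\tilde g_a)u_a(X)^2\le36\,\mathbb E\sum_j\eta_j^2\sqrt{\#S_j}\,|g_{S_j}-\tilde g_{S_j}|\le36R\Big(2\sum_j\eta_j^2H(\tau_j)\Big)^{1/2}.$$
This is at most $CR\sqrt{D\log d}$.

**The fresh batches.** The matrix $X$ lies in the $\mathcal F_j$-measurable set
$$K_j=\{X'\in K:\ |u_a(X')|\le6\eta_j\text{ for all }a\in S_j\}.$$
Squaring is $12\eta_j$-Lipschitz on $[-6\eta_j,6\eta_j]$. So (F3) and smoothness give
$$\mathbb E\Big[\sup_{X'\in K_j}\sum_{a\in S_j}\tilde g_au_a(X')^2\,\Big|\,\mathcal F_j\Big]\le12\eta_j\sigma\,\mathbb E\Big[\Big\|\sum_{a\in S_j}\tilde g_aP_a\Big\|_q\,\Big|\,\mathcal F_j\Big]\le C\eta_j\sqrt{D\,\#S_j}.$$
The sum over $j$ is at most $CR\sqrt{DJ}$. This proves (4).

Since $0\in K$ and $g$ is symmetric, absolute values may be inserted in (4) at the cost of a factor $2$. Also $R^2\le\frac md(2+\Delta)$. Gaussian symmetrization now gives
$$\mathbb E\Delta\le C\sqrt{m_*/m}\,\sqrt{2+\mathbb E\Delta}.$$
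Hence $\mathbb E\Delta\le C\sqrt{m_*/m}$ for $m\ge m_*$. To finish, apply (F4) to the functions $d\cdot u_a(X)^2$, with $U=rd$. ∎

## 4. Proof of Theorem 1(b) and (c)

Let $r'=2^{n-s}$ be the largest power of two not exceeding $\max\{1,r/2\}$. Then $1\le s\le n$, and $r'dns$ is comparable to $m_*$. Put $\nu=m/(r'd)=m2^s/d^2$.

**Stabilizer codes.** Label the Pauli matrices by $(x,z)\in\mathbb F_2^n\times\mathbb F_2^n$ in the usual way, so that two commute exactly when $x\cdot z'=x'\cdot z$. Fix an $s$-dimensional subspace $V\subseteq\mathbb F_2^n$. For a symmetric $n\times n$ matrix $B$ over $\mathbb F_2$, let $W_B=\{(x,Bx):x\in V\}$. The Pauli matrices labelled by $W_B$ commute.

Take a basis $w_1,\dots,w_s$ of $W_B$. The $2^s$ products $\Pi=\prod_i\frac12(I\pm P_{w_i})$ are mutually orthogonal projections of rank $r'$. Each has the form $2^{-s}\sum_{w\in W_B}\pm P_w$, so $|\operatorname{tr}(P_w\Pi)|=r'\mathbf 1_{w\in W_B}$. Let $N_B$ count the samples in $W_B$. Testing on $\Pi/\sqrt{r'}$ gives
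$$\delta_r\ge1-N_B/\nu\quad\text{for every }B.\tag{5}$$

**A planted law.** Let $W_B^\circ=W_B\setminus\{0\}$ and $p=(2^s-1)/d^2\le\frac14$. For a small constant $c_0$, put
$$\varepsilon=\min\{1,\sqrt{c_0ns/\nu}\},\qquad f_B=1-\varepsilon\,\frac{\mathbf 1_{W_B^\circ}-p}{1-p}.$$
This is a probability density with respect to the uniform law on labels. It equals $1-\varepsilon$ on $W_B^\circ$ and is at most $1+\varepsilon/3$ elsewhere.

Under the planted law $\mathbb Q$, choose $B$ uniformly and draw $m$ independent samples from $f_B$. We show that $\mathbb Q$ is close to the true law $\mathbb P$.

For independent $B,B'$, let $T=\dim(V\cap\ker(B-B'))$. Then $\#(W_B^\circ\cap W_{B'}^\circ)=2^T-1$. The uniform average of $f_Bf_{B'}$ is therefore at most $1+2\varepsilon^2(2^T-1)/d^2$, and
$$\chi^2(\mathbb Q\|\mathbb P)\le\sum_{t=1}^s\Pr(T=t)\big(\exp(2c_0ns2^{t-s})-1\big).$$

The space $V$ has at most $4\cdot2^{t(s-t)}$ subspaces of dimension $t$. A uniform symmetric matrix vanishes on a given one with probability $2^{-nt+t(t-1)/2}$. Thus
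$$\Pr(T=t)\le4\cdot2^{-h_t},\qquad h_t=t(n-s)+\tfrac12t(t+1).$$
For integers $1\le t\le s$ we have $s2^{-s}\le t2^{-t}$ and $s^22^{-s}\le\frac94t^22^{-t}$. Writing $ns=(n-s)s+s^2$, we get $ns2^{t-s}\le\frac92h_t$. The $h_t$ are distinct positive integers, so
$$\chi^2(\mathbb Q\|\mathbb P)\le4\sum_{h\ge1}2^{-h}(e^{9c_0h}-1).$$
This tends to $0$ with $c_0$. Fix $c_0$ so that the total variation distance between $\mathbb Q$ and $\mathbb P$ is at most $0.01$.

**Case $\nu\le c_0ns$.** Here $\varepsilon=1$, so under $\mathbb Q$ some $W_B^\circ$ is never sampled. The same holds under $\mathbb P$ with probability at least $0.99$. Two of the corresponding projections give states $\Pi_1/r'$ and $\Pi_2/r'$ that agree on every sample. This proves (c).

If $r\ge2$, then $\Pi_1-\Pi_2$ has rank at most $r$ and all its measurements vanish, so $\delta_r\ge1$. If $r=1$, the identity is sampled with probability at most $m/d^2\le c_0n^2/d$, which is below $0.01$ for large $d$. When it is not sampled, (5) gives $\delta_1\ge1$.

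**Case $\nu>c_0ns$.** Under $\mathbb Q$ and given $B$, the count $N_B$ is binomial with mean at most
$$\frac m{d^2}\big((2^s-1)(1-\varepsilon)+1+\varepsilon/3\big)\le\nu(1-\varepsilon/3).$$
By Chebyshev's inequality, it exceeds $\nu(1-\varepsilon/6)$ with probability at most $36/(c_0ns)$. This is below $0.01$ for large $d$. By (5), $\mathbb P(\delta_r\ge\varepsilon/6)\ge0.98$.

The two cases prove (b). ∎

## 5. Proof of Theorem 2(a)

The rows are now dependent, and the argument of Section 3 loses a factor equal to the number of levels. We avoid that loss by using the martingale structure in Lemma 4.

### 5.1 A chaos estimate

Consider arrays $x=(x^b)_{0\le b<B}$ made of blocks $x^b\in\mathbb C^{\mathbb Z_M}$. Let $K$ be the set of arrays with $|x|\le1$ and at most $k\le M$ nonzero entries. With $\omega=e^{2\pi i/M}$, put
$$u_a(x)=\Big(\sum_p\omega^{-ap}x^b_p\Big)_b\in\mathbb C^B,\qquad a\in\mathbb Z_M.$$
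On $K$ we have $|u_a|^2\le k$ and $\sum_a|u_a|^2\le M$.

Let $g_a,g_a'\in\mathbb C^B$ be independent standard Gaussian vectors. For a family $v=(v_a)$ of vectors in $\mathbb C^B$, write $g\cdot v=(\sum_bg_{a,b}v_{a,b})_a\in\mathbb C^M$.

**Proposition 5.** Let $\Gamma=k\log(2BM)+k\log(2M)\log(eM/k)$, and assume $\Gamma\le M$. For every orthogonal projection $\Pi$ on $\mathbb C^M$,
$$\mathbb E\sup_{x\in K}\big|\langle g\cdot u(x),\Pi(g'\cdot u(x))\rangle\big|\le C\sqrt{M\Gamma}\,\log(eM/\Gamma).$$

*Proof.* As in Section 3, we may drop the absolute value and pass to a finite subset of $K$. Let $x=x(g,g')$ be a maximizer, and write $u=u(x)$. For random families $v,v'$, write
$$[v,v']=\mathbb E\langle g\cdot v,\Pi(g'\cdot v')\rangle .$$
We must bound $[u,u]$. Lemma 4 will always be applied to the pairs $(g_a,g'_a)$.

**Step 1: the seed.** Let $\eta_j=2^{1-j}\sqrt k$, and let $k_b$ be the number of nonzero entries of $x^b$. For $l\ge1$, *class $l$* consists of the blocks with $\eta_{l+1}^2<k_b\le\eta_l^2$. Only indices $l$ with $\eta_l\ge1$ can occur, and sums over $l$ run over these. If class $l$ has $L_l$ blocks, then
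$$\sum_l\eta_l^2L_l\le4k.\tag{6}$$

Let $x_{(l)}$ be the restriction of $x$ to class $l$. Let $\alpha_l$ be $|x_{(l)}|$ rounded up to a multiple of $1/k$. At most $k$ classes are nonempty, so $\sum_l\alpha_l^2\le4$. The *header* of class $l$ is its list of blocks together with $\alpha_l$.

For each nonempty class, apply Lemma 3 to $x_{(l)}/\alpha_l$, in the space of arrays on the blocks of that class. Use the maps $u_a$, the tolerances $\eta_j/4$ for $j\ge l$, and the norm
$$\Big(\sum_b\|Y^b\|_q^2\Big)^{1/2},\qquad q=2+\log(M/\eta_l^2).$$
The parameters are $\ell=2L_l$, $\kappa=q-1$, $\lambda=M^{1/q}$ and $\sigma=\eta_l^{1-2/q}$. We obtain words $w_{l,j}$ and points $y_{l,j}$ with
$$\sum_{j\ge l}\eta_j^2\operatorname{len}(w_{l,j})\le C\eta_l^2\log(eM/\eta_l^2).$$
Empty classes get empty words and $y_{l,j}=0$.

Let $\tau_j$ consist of the headers of the classes $l\le j$ and the words $w_{l,i}$ with $l\le i\le j$. It determines $v_{a,j}=\sum_{l\le j}\alpha_lu_a(y_{l,j})$. Different classes occupy different coordinates of $\mathbb C^B$, so
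$$|u_a-v_{a,j}|^2\le\frac{\eta_j^2}{16}\sum_l\alpha_l^2+\sum_{b:\,k_b\le\eta_{j+1}^2}k_b|x^b|^2\le\eta_j^2 .$$

Apply (1) to each list of blocks, and to each word conditionally on its header. Together with (2), this gives
$$\sum_j\eta_j^2H(\tau_j)\le C\,\mathbb E\sum_l\eta_l^2\Big(L_l\log(2B)+\log(2k)+\big(L_l+\log(2M)\big)\log\frac{eM}{\eta_l^2}\Big)\le C\Gamma.\tag{7}$$
For the terms containing $L_l$, the last step uses (6) and $\eta_l\ge1$. For the others it uses $\sum_l\eta_l^2\log(eM/\eta_l^2)\le Ck\log(eM/k)$.

Let $J\ge1$ be least with $\eta_J\le1$, and form the levels of Section 2.4. Put $\beta_a=\eta_{j(a)}$, so that $\sum_a\beta_a^2\le2M$ by (3). Define $v^h_a=v_{a,j(a)+h}$ for $h\ge0$, and $v^{-1}=0$. For $h\ge0$,
$$|u_a-v_a^h|\le2^{-h}\beta_a,\qquad|v_a^h|\le7\beta_a,\qquad|v_a^h-v_a^{h-1}|\le7\cdot2^{-h}\beta_a.\tag{8}$$
Call a family $v$ *$h$-adapted* if $\tau_{j+h}$ determines $v_{S_j}$ for every $j$. Both $v^h$ and $v^{h-1}$ are $h$-adapted.

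**Step 2: adapted families.** Suppose $v,v'$ are $h$-adapted and $|v_a|,|v_a'|\le\beta_a$. We claim that
$$\mathbb E|g\cdot v|^2\le C(M+4^h\Gamma),\qquad\big|[v,v']\big|\le C\big(2^h\sqrt{M\Gamma}+4^h\Gamma\big).\tag{9}$$

Apply Lemma 4 with the transcript $(\tau_{j+h})_{j\le J}$. By (7),
$$\mathbb E|(g-\tilde g)\cdot v|^2\le2\sum_j\eta_j^2H(\tau_{j+h})\le C4^h\Gamma .$$
Since $v_{S_j}$ is $\mathcal F_j$-measurable, $\mathbb E|\tilde g\cdot v|^2=2\,\mathbb E\sum_a|v_a|^2\le4M$. The same bounds hold for $g'$ and $v'$.

Next, $\mathbb E\langle\tilde g\cdot v,\Pi(\tilde g'\cdot v')\rangle=0$. To see this, split both vectors by levels, and condition the $(i,j)$ term on $\mathcal F_{\max(i,j)}$. If $i\ne j$, one factor is measurable and the other is centered. If $i=j$, the factors are conditionally independent and centered. Now (9) follows from Cauchy–Schwarz.

**Step 3: the residual.** Let $\rho=g\cdot(u-v^h)$. We claim that
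$$\mathbb E|\rho|^2\le C(\Gamma+4^{-h}M).\tag{10}$$
The same proof applies with $g'$ in place of $g$.

Round the real and imaginary parts of each $\rho_a$ towards zero, to multiples of $2^{-h}\beta_a$. Call the result $z$, and put $Z^2=\mathbb E|z|^2<\infty$. Then
$$|\rho-z|^2\le4^{1-h}M,\qquad|z|^2\le\langle z,\rho\rangle .$$
It therefore suffices to bound $Z$.

We add $z$ to the seed, one level at a time. Given $\tau_j$, the vector $z_{S_j}/\eta_{j+h}$ lies in $\mathbb Z^{2\#S_j}$. Gibbs' inequality with $\pi(y)\propto e^{-|y|^2/12}$ gives
$$H(z_{S_j}\mid\tau_j)\le\mathbb E\Big[\frac{|z_{S_j}|^2}{12\eta_{j+h}^2}+C\,\#S_j\Big].$$
The transcript $\tau_j'=(\tau_{j+h},z_{S_1},\dots,z_{S_j})$ satisfies
$$H(\tau'_j)\le H(\tau_{j+h})+\sum_{i\le j}H(z_{S_i}\mid\tau_i).$$
Apply Lemma 4 to $\tau'$, obtaining a new $\tilde g$ and a new filtration. By (7), (8) and summation of the geometric weights,
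$$\mathbb E|(g-\tilde g)\cdot(u-v^h)|^2\le2\sum_{j\le J}\eta_{j+h}^2H(\tau_j')\le\tfrac29Z^2+C(\Gamma+4^{-h}M).\tag{11}$$

Now write
$$Z^2\le\mathbb E\langle z,(g-\tilde g)\cdot(u-v^h)\rangle-\mathbb E\langle z,\tilde g\cdot v^h\rangle+\mathbb E\langle z,\tilde g\cdot u\rangle.\tag{12}$$
The middle term vanishes, because $z_{S_j}$ and $v^h_{S_j}$ are $\mathcal F_j$-measurable.

For the last term, we use the linearity of $u$ in $x$:
$$\langle z,\tilde g\cdot u\rangle=\operatorname{Re}\sum_{b,p}x_p^bG_{b,p}\le\sqrt k\,\max_{b,p}|G_{b,p}|,\qquad G_{b,p}=\sum_j\sum_{a\in S_j}\bar z_a\omega^{-ap}\tilde g_{a,b}.$$
Let $G$ be any of the $4BM$ variables $\pm\operatorname{Re}G_{b,p}$, $\pm\operatorname{Im}G_{b,p}$. Its $j$th summand is $\mathcal F_{j+1}$-measurable and has law $N(0,|z_{S_j}|^2)$ given $\mathcal F_j$. Hence $\mathbb E\exp(\theta G-\theta^2|z|^2/2)=1$ for every $\theta>0$.

Summing over these variables and using Jensen's inequality gives
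$$\theta\,\mathbb E\max G\le\log(4BM)+\theta^2Z^2/2 .$$
After optimizing $\theta$, the last term of (12) is at most $2Z\sqrt{k\log(4BM)}\le CZ\sqrt\Gamma$.

By (11), (12) and Cauchy–Schwarz,
$$Z^2\le\tfrac12Z^2+CZ\sqrt{\Gamma+4^{-h}M}.$$
This proves (10).

**Step 4: summation.** Let $h_*\ge0$ be least with $4^{-h_*}M\le\Gamma$, so that $2^{h_*}\le2\sqrt{M/\Gamma}$. By (8), (9), (10) and Cauchy–Schwarz,
$$\big|[u,u]-[v^{h_*},v^{h_*}]\big|\le C\sqrt{M\Gamma}.$$
Also,
$$[v^{h_*},v^{h_*}]=\sum_{h=0}^{h_*}\Big([v^h-v^{h-1},v^h]+[v^{h-1},v^h-v^{h-1}]\Big).$$
By (8) and (9), each summand is at most $C2^{-h}(2^h\sqrt{M\Gamma}+4^h\Gamma)\le C\sqrt{M\Gamma}$. There are at most $C\log(eM/\Gamma)$ summands. ∎

### 5.2 Reduction to Proposition 5

After permuting columns and relabelling $\xi$, we may write $\Phi=\Phi_\xi=m^{-1/2}(\xi_{i+j})$. The Toeplitz model is a column submatrix of the circulant model of length $2N$, so we treat only the circulant model. Suprema below are over real $k$-sparse unit vectors.

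**Decoupling.** Let $\xi'$ be an independent copy of $\xi$. By Jensen's inequality,
$$\mathbb E\delta_k(\Phi)\le\mathbb E\sup_x\big||\Phi_\xi x|^2-|\Phi_{\xi'}x|^2\big|=\mathbb E\sup_x|\langle\Phi_{\xi+\xi'}x,\Phi_{\xi-\xi'}x\rangle|.$$
For Gaussians, $\xi+\xi'$ and $\xi-\xi'$ are independent Gaussian vectors.

For signs, condition on the set where $\xi$ and $\xi'$ agree. The two vectors are then twice independent sign vectors with complementary supports. Jensen's inequality lets us fill in their missing coordinates with independent signs. It then lets us multiply each sign by the modulus of an independent Gaussian, at the cost of a constant.

In both cases,
$$\mathbb E\delta_k(\Phi)\le C\,\mathbb E\sup_x|\langle\Phi_\zeta x,\Phi_{\zeta'}x\rangle|,\tag{13}$$
where $\zeta,\zeta'$ are independent standard Gaussian vectors in $\mathbb R^N$.

**Blocks.** Let $M=2m$ and $B=\lceil N/m\rceil$. For $0\le b<B$, define vectors on $\mathbb Z_M$ by
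$$x^b_p=x_{(bm+p)\bmod N}\quad(|p|<m),\qquad\zeta^b_t=\zeta_{bm+t}\quad(0\le t<m,\ bm+t<N),$$
with all other entries zero. Then
$$\sqrt m\,(\Phi_\zeta x)_i=\sum_b\sum_{t\in\mathbb Z_M}\zeta^b_tx^b_{t-i}\qquad(0\le i<m).\tag{14}$$
Each integer is represented as $bm+p$ at most twice, and all these integers lie in $(-m,N+m)$. So each entry of $x$ is copied at most six times. The array $(x^b)/\sqrt6$ has norm at most one and at most $6k$ nonzero entries. Also $2N\le BM\le4N$.

**Fourier transform.** The form in (13) is real-bilinear in the two noise arrays. By Jensen's inequality, its expected supremum can only increase if we replace them by independent standard complex Gaussian arrays with no zero padding.

Regard the right side of (14) as a vector indexed by all of $\mathbb Z_M$. Its unitary Fourier transform is $g\cdot u(x)$, where $g_{a,b}=M^{-1/2}\sum_t\omega^{at}\zeta_t^b$ is again standard Gaussian. Restriction to $0\le i<m$ becomes an orthogonal projection $\Pi$.

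Put $\Gamma_0=k\log(2N)+k\log(2m)\log(em/k)$. Proposition 5, with sparsity $6k$, gives
$$\mathbb E\delta_k(\Phi)\le C\sqrt{\Gamma_0/m}\,\log(em/\Gamma_0)\qquad\text{whenever }m\ge\max\{k,C\Gamma_0\}.\tag{15}$$

Finally, suppose $m\ge t\Lambda$ with $t$ large, and put $y=m/k$. Then
$$\frac{\Gamma_0}m=\frac{\log(2N)}y+\frac{\log y\,\log(ey)}y+\frac{\log(2k)\log(ey)}y\le\frac{C\log^2t}t.$$
For the third term we used $y\ge t\log k\log\log(8k)$ and the fact that $\log(ey)/y$ decreases for $y\ge1$. Take $t$ large in terms of $\delta$ and $\gamma$, and apply (15) and Markov's inequality. ∎

## 6. Proof of Theorem 2(b)

We find about $\log\log m$ frequencies that $\Phi$ amplifies by a factor of order $\sqrt{\log m}$, and one sparse vector that is large at all of them. Like the standard extremal examples for Chang's lemma, this vector resembles the indicator of a Bohr set.

**Lemma 6.** There is an absolute constant $C_1$ such that the following holds for all large $m\le N$. If $k_*=\lceil C_1m/(\log m\log\log m)\rceil$, then $\delta_{k_*}(\Phi)>1$ with probability at least $1-Cm^{-c}$.

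*Proof.* Again write $\Phi=m^{-1/2}(\xi_{s+j})$. Let $\omega=e^{2\pi i/m}$ and
$$A_{\theta j}=m^{-1/2}\sum_{s=0}^{m-1}\omega^{\theta s}\xi_{s+j},\qquad\theta\in\mathbb Z_m .$$
By Parseval's identity, $|Ax|^2=m|\Phi x|^2$.

Put $L=\lfloor\frac12\log\log m\rfloor$. Choose $L$ disjoint groups of at least $\sqrt m$ integers in $(0,m/2)$. For $0<\theta<m/2$, the vectors $(\sqrt{2/m}\cos(2\pi\theta s/m))_s$ are orthonormal. Apply (F5) to each group. With probability at least $1-Cm^{-c}$, there is a set $\Theta$ of $L$ frequencies with
$$|A_{\theta0}|\ge2c_1\sqrt{\log m}\qquad(\theta\in\Theta),$$
where $c_1>0$ is absolute.

These entries stay large in nearby columns, because
$$\omega^{\theta j}A_{\theta j}-A_{\theta0}=m^{-1/2}\Big(\sum_{s=m}^{m+j-1}\omega^{\theta s}\xi_s-\sum_{s=0}^{j-1}\omega^{\theta s}\xi_s\Big).$$
Each sum has $j$ independent subgaussian terms. By a union bound, with probability at least $1-1/m$ the difference has modulus at most $C\sqrt{\varepsilon\log m}$ for all $\theta$ and all $0\le j\le\varepsilon m$. For a small absolute $\varepsilon$, it follows that
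$$|A_{\theta j}|\ge c_1\sqrt{\log m}\qquad(\theta\in\Theta,\ 0\le j\le\varepsilon m).$$

Classify these columns by the quadrants containing the $L$ numbers $A_{\theta j}$, $\theta\in\Theta$. Some class has at least $\varepsilon m4^{-L}\ge\varepsilon m/(\log m)^{0.7}$ columns. This exceeds $k_*$ for large $m$.

Let $x$ be the normalized indicator of $k_*$ columns in that class. A sum of complex numbers in one quadrant has modulus at least $1/\sqrt2$ times the sum of their moduli. Hence
$$|\Phi x|^2\ge\frac1m\sum_{\theta\in\Theta}|(Ax)_\theta|^2\ge\frac{c_1^2Lk_*\log m}{2m}>2,$$
provided $C_1$ is large enough. ∎

Choose $m_0=m_0(\gamma)$ so that Lemma 6 applies, with failure probability at most $\gamma$, for all $m\ge m_0$. Suppose $\delta_k(\Phi)\le\frac12$. By (F6), $m\ge k$ and $m\ge ck\log(eN/k)$.

If $m<m_0$, then $k<m_0$, and these bounds already give $m>c_\gamma\Lambda$ for a suitable $c_\gamma$.

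If $m\ge m_0$, then outside an event of probability at most $\gamma$, Lemma 6 forces $k<k_*$. Therefore
$$m\ge ck\log m\log\log m\ge ck\log k\log\log(8k).$$
Combining this with $m\ge ck\log(eN/k)$ and $\log N=\log(N/k)+\log k$ gives $m\ge c\Lambda$. Taking $c_\gamma<c$ proves Theorem 2(b). ∎
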